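\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\def\eps{\epsilon}
\def\reals{{\mathbb R}}
\def\K{{\mathcal K}}
\def\LL{{\mathcal L}}
\def\B{{\mathcal B}}
\def\W{{\mathcal W}}
\def\HH{{\mathcal H}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\lin}{span}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On Flats Crossing $k$-Wise Intersecting Convex Sets in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that any $k$ members of a finite family of convex sets in $\reals^d$ have a common point. B\'ar\'any and Kalai asked for which $k,r,d$ there must be an $r$-dimensional flat that crosses a fixed fraction of the family. Rubin recently settled the first open case, that of lines and pairwise intersecting sets in $\reals^3$.

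We answer the question for all $2\leq k\leq d$, up to absolute constant factors. The least such $r$ satisfies
\[
r=\Theta\left(\min\left\{d,\ \frac dk\ln\frac{2d}{k}\right\}\right)\qquad\text{and}\qquad d-r=\Theta\left(d^{1-1/k}\right),
\]
with constants that depend on neither $k$ nor $d$. In particular, flats of dimension $1\leq r<d/2$ require $k=\Theta((d/r)\ln (r+1))$. On the positive side of our bounds, boundedly many flats cross the entire family. On the negative side, there are arbitrarily large families in which no flat crosses more than $O(d^3)$ sets. We also show that a single $r$-flat crossing every member is guaranteed if and only if $k\geq d-r+1$.

The upper bound on $r$ rests on a fixed-point argument in the space of projective transformations. The lower bound is a multi-scale algebraic construction.
\end{abstract}

\section{Introduction}

We write $[n]=\{1,\ldots,n\}$. An {\it $r$-flat} is an $r$-dimensional affine subspace of $\reals^d$, and it {\it crosses} every set that it intersects. A family is crossed by a collection of flats if each of its members is crossed by one of them. A family is {\it $k$-wise intersecting} if any $k$ or fewer of its members have a common point. The constants in the $O$ and $\Theta$ notation are absolute unless we say otherwise.

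\subsection{Helly's theorem and transversal flats}

By Helly's theorem, a finite $(d+1)$-wise intersecting family of convex sets in $\reals^d$ has a common point. Horn \cite{Horn} and Klee \cite{Klee} studied what survives under a weaker hypothesis. The simplest form of their result follows by projecting to $\reals^{d-r}$ and applying Helly's theorem there.

\begin{theorem}[\cite{Horn,Klee}]\label{Thm:Horn}
If $k\geq d-r+1$, then every finite $k$-wise intersecting family of convex sets in $\reals^d$ is crossed by a single $r$-flat.
\end{theorem}

For points and hyperplanes there is a rich theory of two weaker conclusions: that one flat crosses a fixed fraction of the family, and that boundedly many flats cross all of it. Its main results are the $(p,q)$-theorems of Alon and Kleitman \cite{AlonKleitman} and of Alon and Kalai \cite{AlonKalai}. Both tools of this theory fail already for lines in $\reals^3$. There is no fractional Helly theorem \cite{AKMM}, and there are no weak $\eps$-nets \cite{CGH}. Positive results for flats of intermediate dimension have mostly concerned sets of restricted shape \cite{JungPalvolgyi} or families with few members \cite{DHL,MontejanoKarasev}.

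\subsection{Flats crossing $k$-wise intersecting convex sets}

A question of Mart\'inez-Sandoval, Rold\'an-Pensado and Rubin \cite{MRR} suggested that Theorem \ref{Thm:Horn} can be improved if only a fraction of the sets is to be crossed. Special cases of their question were treated in \cite{Barany,BDPV}, and Rubin then proved its uncolored version.

\begin{theorem}[Rubin \cite{Rubin}]\label{Thm:Rubin}
For any $n$ pairwise intersecting convex sets in $\reals^3$, some line crosses $\Theta(n)$ of them.
\end{theorem}

B\'ar\'any and Kalai \cite[Section 8.1]{BaranyKalai} had presented this statement as the first open instance of the following problem, which is also raised at the end of \cite{Rubin}.

\begin{problem}[B\'ar\'any and Kalai]\label{Problem}
Find the triples $(k,r,d)$ for which there is $\beta=\beta(k,r,d)>0$ such that, in every finite $k$-wise intersecting family $\K$ of convex sets in $\reals^d$, at least $\beta|\K|$ members are crossed by one $r$-flat.
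\end{problem}

Let $r(k,d)$ be the least $r$ with this property. Let $r^*(k,d)$ be the least $r$ for which every such family can be crossed by a number of $r$-flats that depends only on $d$. For $2\leq k\leq d$ we have
\begin{equation}\label{Eq:Old}
\lfloor d/k\rfloor\ \leq\ r(k,d)\ \leq\ r^*(k,d)\ \leq\ d-k+1 .
\end{equation}
The lower bound comes from generic flats of codimension $\lfloor d/k\rfloor$, and the upper bound is Theorem \ref{Thm:Horn}. Theorem \ref{Thm:Rubin} says that $r(2,3)=1$.

\subsection{Our result}

We solve Problem \ref{Problem} in its entire range, up to absolute constant factors in both the dimension and the codimension of the flat.

\begin{theorem}\label{Thm:Main}
Let $2\leq k\leq d$, and let $r$ be either $r(k,d)$ or $r^*(k,d)$. Then
\[
r=\Theta\left(\min\left\{d,\ \frac dk\ln\frac{2d}{k}\right\}\right)
\qquad\text{and}\qquad
\tfrac12\, d^{1-1/k}\ \leq\ d-r\ <\ 160\,d^{1-1/k}.
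\]
\end{theorem}

The first estimate is the informative one for $k\geq\ln d$, and the second for $k\leq \ln d$. The lower bounds on $r$ hold in a strong form: in our examples, however many sets they have, no flat of the given dimension crosses more than $2(d+1)^3$ of them.

The main point of the theorem is that $k$ may grow with $d$, and neither bound in (\ref{Eq:Old}) gives the right order in general. For example, $\Theta(\ln d)$-wise intersections are necessary and sufficient for a flat of dimension $\lfloor d/2\rfloor$. For smaller flats the answer is as follows.

\begin{corollary}\label{Cor:k}
Let $1\leq r<d/2$. The least $k$ with $r(k,d)\leq r$, and the least $k$ with $r^*(k,d)\leq r$, are both $\Theta\left(\frac dr\ln (r+1)\right)$.
\end{corollary}

All of this gain over Theorem \ref{Thm:Horn} disappears if one flat has to cross the whole family. In Theorem \ref{Thm:Single} we show that Theorem \ref{Thm:Horn} is best possible for every $d$ and $r$.

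\medskip
We now describe the two halves of the argument. For the upper bound on $r$, we replace the sets by cones in $\reals^{d+1}$ and put $c=d-r$. We look for one linear map after which no cone is close to a $c$-dimensional subspace. Once we have it, any sufficiently dense finite set of flats crosses all the sets, so no weak $\eps$-net is needed. If there is no such map, Brouwer's theorem gives a map for which the approximating subspaces are evenly spread. Some $k$ of these subspaces then have trivial intersection, although the corresponding cones meet.

The lower bound is the harder half. The sets cannot have low dimension, because a flat that contains one of them crosses them all. We choose a point $x_S$ for each $k$-subset $S$ of $[n]$ and let $K_t$ be the convex hull of the points with $t\in S$. The point $x_S$ is a sum of $k$ terms, one for each $s\in S$, and the term of $s$ is linear in a generic parameter $W^s$. Suppose that a convex combination of vertices of $K_t$ lies in a given flat. We show that varying $W^t$ moves this combination in all $d$ directions, while the terms of the other indices essentially stay in a small subspace. The incidence therefore imposes an approximate algebraic condition on $W^t$, and a flat has too few degrees of freedom to satisfy many such conditions. The difficulty is that the combination may be concentrated near any face of $K_t$, with weights of very different sizes. We deal with this by building each term from layers of decreasing magnitude, each layer having twice as many parameters as the one before.

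\subsection{Paper organization}

Section \ref{Sec:Prelim} states our two main ingredients, Theorems \ref{Thm:Tight} and \ref{Thm:Construction}, along with some auxiliary facts. Section \ref{Sec:Main} derives Theorem \ref{Thm:Main} and Corollary \ref{Cor:k} from them. The ingredients are proved in Sections \ref{Sec:Tight} and \ref{Sec:Construction}. Section \ref{Sec:Discussion} treats transversals by a single flat and lists open problems.

\section{Preliminaries}\label{Sec:Prelim}

Throughout, $D=d+1$, and $c=d-r$ is the codimension of the flats under discussion. For $x\in\reals^d$ we put $\hat x=(x,1)\in\reals^D$. The orthogonal projection onto a subspace $L$ is denoted by $P_L$. Matrices carry the inner product $\langle A,B\rangle=\tr(A^{T}B)$ and the corresponding norm.

\medskip
\noindent{\bf Two standard facts.} The first is a consequence of Jacobi's formula for weighted least squares; see \cite{BenTal}. Its short proof is recalled in Appendix \ref{App}.

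\begin{lemma}\label{Lem:Jacobi}
For any vectors $z_1,\ldots,z_m$ in a Euclidean space there is a number $C$ with the following property. For all weights $\lambda_1,\ldots,\lambda_m\geq0$ and every $i\in[m]$, there is a vector $w$ with $\|w\|\leq C$ and
$\sum_{j}\lambda_j\langle w,z_j\rangle z_j=\lambda_iz_i$.
\end{lemma}

The second collects basic properties of semi-algebraic sets \cite[Sections 2.8 and 5.2]{BCR}. A union of a semi-algebraic family of sets of dimension at most $q$, over a parameter space of dimension at most $p$, has dimension at most $p+q$. Moreover, if $\Sigma\subset\reals^m$ has dimension less than $m$ and is defined by a first-order formula with coefficients in a subfield $\mathbb K\subset\reals$, then some non-zero polynomial over $\mathbb K$ vanishes on $\Sigma$.

\subsection{Tight families of subspaces}

\noindent{\bf Definition.} A set $\LL$ of $c$-dimensional linear subspaces of $\reals^D$ is {\it tight} if $\frac cD I\in\conv\{P_L\mid L\in\LL\}$. In the language of \cite{Casazza}, such a set supports a tight frame of subspaces.

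\medskip
The next theorem, proved in Section \ref{Sec:Tight}, reduces the upper bound to linear algebra.

\begin{theorem}\label{Thm:Tight}
Let $0\leq r<d$ and $k\geq1$. Suppose that every tight set of $c$-dimensional subspaces of $\reals^D$ has members $L_1,\ldots,L_k$, not necessarily distinct, with $L_1\cap\cdots\cap L_k=\{0\}$. Then every finite $k$-wise intersecting family of convex sets in $\reals^d$ is crossed by $f(d)$ flats of dimension $r$, where $f(d)$ depends only on $d$.
\end{theorem}

\begin{lemma}\label{Lem:Greedy}
The hypothesis of Theorem \ref{Thm:Tight} holds if $k\geq j+\lfloor D(c/D)^j\rfloor$ for some integer $j\geq0$.
\end{lemma}

\begin{proof}
This is the usual greedy covering argument. Let $\LL$ be tight, and let $X$ be a subspace. A weighted average of the numbers $\tr(P_XP_L)$, for $L\in\LL$, equals $\frac cD\dim X$. Since $\dim(X\cap L)\leq\tr(P_XP_L)$, some $L\in\LL$ satisfies $\dim(X\cap L)\leq\frac cD\dim X$. Start with $X=\reals^D$ and repeatedly replace $X$ by such an intersection. After $j$ steps the dimension is at most $\lfloor D(c/D)^j\rfloor$. Each further step lowers it by at least one, until it is zero.
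\end{proof}

\subsection{Evasive triples}

\noindent{\bf Definition.} A triple $(k,r,d)$ is {\it evasive} if for every $n$ there are $k$-wise intersecting convex polytopes $K_1,\ldots,K_n\subset\reals^d$ such that no flat of dimension at most $r$ crosses more than $2(d+1)^3$ of them.

\medskip
If $(k,r,d)$ is evasive then $r(k,d)>r$. A triple stays evasive when $k$ or $r$ is decreased, or $d$ is increased. Points in general position show that $(1,r,d)$ is evasive for $r<d$. The following theorem is proved in Section \ref{Sec:Construction}.

\begin{theorem}\label{Thm:Construction}
If $k\geq2$, $r\geq 0$ and $d-r\geq160\,d^{1-1/k}$, then $(k,r,d)$ is evasive.
\end{theorem}

To reach large values of $k$ we combine several examples. The rapidly changing weights in the next proof are in the spirit of the stretched point sets of \cite{BMN}.

\begin{lemma}\label{Lem:Join}
If $(k',r,d')$ and $(k'',r,d'')$ are evasive, then so is $(k'+k'',\,r,\,d'+d''+1)$.
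\end{lemma}

\begin{proof}
Let $n\geq k'+k''$, and let $(K'_t)_{t\in[n]}$ and $(K''_t)_{t\in[n]}$ be families as in the definition. Let $\Delta$ bound the diameter of the union of each family. By compactness, we can choose $\tau\in(0,1)$ so small that no flat of dimension at most $r$ comes within distance $\tau\Delta$ of more than $2(d'+1)^3$ sets $K'_t$, or of more than $2(d''+1)^3$ sets $K''_t$.

Split each $(k'+k'')$-subset $S\subset[n]$ into the set $S'$ of its $k'$ smallest elements and the remainder $S''$. Choose $x'_S\in\bigcap_{t\in S'}K'_t$ and $x''_S\in\bigcap_{t\in S''}K''_t$, and put
\[
p_S=\left(\hat x'_S,\ \omega_S\,\hat x''_S\right)\in\reals^{d'+1}\times\reals^{d''+1},\qquad \omega_S=\tau^{2\max S'}.
\]
Identify $\reals^{d'+d''+1}$ with the hyperplane on which the last coordinates of the two factors add up to $1$. Let $K_t$ be the intersection of this hyperplane with the cone generated by $\{p_S\mid t\in S\}$. These polytopes are $(k'+k'')$-wise intersecting.

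Let $F$ be a flat of dimension at most $r$ in this hyperplane. The projections of its linear span to the two factors have dimension at most $r+1$. They therefore define flats $F'\subset\reals^{d'}$ and $F''\subset\reals^{d''}$, possibly empty, of dimension at most $r$. Suppose that $F$ crosses $K_t$ at the point $\sum_{S\ni t}\mu_Sp_S$, where $\mu_S\geq0$. Put
\[
a'=\sum_{S:\,t\in S'}\mu_S,\qquad a''=\sum_{S:\,t\in S''}\mu_S,\qquad b'=\sum_{S:\,t\in S'}\mu_S\omega_S,\qquad b''=\sum_{S:\,t\in S''}\mu_S\omega_S .
\]
Then $b'\leq\tau^{2t}a'$ and $b''\geq\tau^{2t-2}a''$. If $a''\leq\tau a'$, the point $\sum\mu_Sx'_S/(a'+a'')$ of $F'$ is within distance $\tau\Delta$ of $K'_t$. Otherwise $b'\leq\tau b''$, and the point $\sum\mu_S\omega_Sx''_S/(b'+b'')$ of $F''$ is within distance $\tau\Delta$ of $K''_t$. Hence $F$ crosses at most $2(d'+1)^3+2(d''+1)^3\leq2(d'+d''+2)^3$ sets.
\end{proof}

\section{Proof of Theorem \ref{Thm:Main}}\label{Sec:Main}

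Since $r(k,d)\leq r^*(k,d)$, it is enough to bound $r^*$ from above and $r$ from below.

\medskip
\noindent{\bf The codimension.} Theorem \ref{Thm:Construction} gives $d-r(k,d)<160\,d^{1-1/k}$. For the other direction, take $c=\lceil D^{1-1/k}\rceil-1$, so that $\frac12d^{1-1/k}\leq c\leq d$. Then $D(c/D)^k<1$, and Lemma \ref{Lem:Greedy} applies with $j=k$. Theorem \ref{Thm:Tight} now gives $d-r^*(k,d)\geq c$.

\medskip
\noindent{\bf The upper bound on the dimension.} Write $\ell=r+1$, so that $c/D=1-\ell/D$. Let $j=\lceil k/2\rceil$, and suppose that $\frac{2D}{k}\ln\frac{2D}{k}\leq\ell\leq d$. Then $D(c/D)^j\leq De^{-k\ell/(2D)}\leq k/2$, and Lemma \ref{Lem:Greedy} applies. Together with the trivial bound $r^*(k,d)\leq d$, this yields
\[
r^*(k,d)\leq\min\left\{d,\ \frac{2D}{k}\ln\frac{2D}{k}\right\}.
\]

\medskip
\noindent{\bf The lower bound on the dimension.} We first show that, for every integer $\ell$ with $1\leq\ell\leq D/2$,
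\begin{equation}\label{Eq:Evasive}
(k,\ell-1,d)\ \text{is evasive whenever}\ \ k\leq\frac{D\ln(2\ell)}{48\,\ell}.
\end{equation}
Let $d_0=2\ell-1$ and $k_0=\max\{1,\lfloor\log_{320}d_0\rfloor\}$. The triple $(k_0,\ell-1,d_0)$ is evasive. This was noted above for $k_0=1$. For $k_0\geq2$ it follows from Theorem \ref{Thm:Construction}, because $160\,d_0^{1-1/k_0}\leq d_0/2\leq\ell$. Also $320^{2k_0}\geq320^{k_0+1}\geq2\ell$, so $k_0\geq\frac1{12}\ln(2\ell)$. Use Lemma \ref{Lem:Join} to combine $m=\lfloor D/(2\ell)\rfloor\geq D/(4\ell)$ copies of this triple. The result is the evasive triple $(mk_0,\ell-1,2m\ell-1)$, and (\ref{Eq:Evasive}) follows.

Now put $x=D/k$ and $\ell_0=\lfloor x\ln(2x)/1000\rfloor$, and suppose that $\ell_0\geq1$. Then $\ln(2\ell_0)\geq0.048\ln(2x)$. Indeed, for $2x\leq10^6$ the right-hand side is less than $\ln2$, and for $2x>10^6$ we have $2\ell_0\geq\sqrt{2x}$. It follows that $\ell_0/\ln(2\ell_0)\leq x/48$. The function $\ell/\ln(2\ell)$ is non-decreasing on the positive integers, so (\ref{Eq:Evasive}) applies to $\ell=\min\{\ell_0,\lfloor D/2\rfloor\}$ and gives $r(k,d)\geq\ell$. In every case $r(k,d)\geq1$, as hyperplanes in general position show. Therefore
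\[
r(k,d)\geq\frac12\min\left\{\frac D2,\ \frac{x\ln(2x)}{1000}\right\},
\]
which completes the proof. $\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{Cor:k}.} Let $\ell=r+1$. The lower bound is (\ref{Eq:Evasive}). For the upper bound, apply Lemma \ref{Lem:Greedy} with $j=\lceil(D/\ell)\ln\ell\rceil$. Then $D(c/D)^j\leq D/\ell$, so $k=j+\lfloor D/\ell\rfloor$ suffices. $\Box$

\section{Proof of Theorem \ref{Thm:Tight}}\label{Sec:Tight}

By Helly's theorem we may assume that $k\leq d$. Any constant that depends on $k,r,d$ can then be chosen to depend only on $d$. Let $\K$ be the given family. In this section $S$ ranges over the non-empty sub-families of $\K$ with at most $k$ members.

We may also assume that every intersection $\bigcap S$ has non-empty interior. To see this, choose a point in each $\bigcap S$, and shrink each $K\in\K$ to the convex hull of the points chosen for the sub-families $S\ni K$. Apply the theorem to smaller and smaller neighborhoods of these polytopes. The flats that meet a fixed ball form a compact set, so we can pass to a limit.

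For each $S$, fix $D$ affinely independent points $x\in\bigcap S$, and let $X_S$ be the invertible matrix with columns $\hat x$. Let $\mathfrak h$ be the space of symmetric $D\times D$ matrices of trace zero. For $h\in\mathfrak h$ put
\[
M_S(h)=\frac{e^hX_S}{\|e^hX_S\|}.
\]
We say that a $c$-dimensional subspace $L$ {\it $\eta$-approximates $K$ at $h$} if $\|(I-P_L)M_S(h)\|\leq\eta$ for every $S\ni K$.

\medskip
\noindent{\bf The choice of $\eta$.} By Carath\'eodory's theorem, every tight set contains a tight $D^2$-tuple, with repetitions allowed. The tight $D^2$-tuples form a compact set. To each of them assign the maximum, over all choices of members $L_1,\ldots,L_k$, of the least eigenvalue of $\sum_i(I-P_{L_i})$. This function is continuous, and it is positive by the hypothesis of the theorem. Hence there is $\eta=\eta(d)>0$ such that every tight set has members $L_1,\ldots,L_k$ with
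\begin{equation}\label{Eq:Eta}
\sum_{i=1}^k\|(I-P_{L_i})M\|^2\geq2k\eta^2\|M\|^2\qquad\text{for every $D\times D$ matrix }M.
\end{equation}

The next proposition is inspired by the radial isotropic position of Barthe \cite{Barthe} and Forster \cite{Forster}. Its proof uses the partition of unity argument of Browder \cite{Browder}.

\begin{proposition}\label{Prop:Position}
There is $h\in\mathfrak h$ at which no member of $\K$ is $(\eta/2)$-approximated by a $c$-dimensional subspace.
\end{proposition}

\begin{proof}
Suppose not. Let $\LL(h)$ be the set of $c$-dimensional subspaces that $\eta$-approximate some member of $\K$ at $h$. Each $\LL(h)$ is non-empty, and the set of pairs $(h,L)$ with $L\in\LL(h)$ is closed.

No set $\LL(h)$ is tight. Otherwise, choose $L_1,\ldots,L_k\in\LL(h)$ as in (\ref{Eq:Eta}), let $L_i$ approximate $K_i$, and put $S=\{K_1,\ldots,K_k\}$. For $M=M_S(h)$, the left-hand side of (\ref{Eq:Eta}) is at most $k\eta^2$, whereas $\|M\|=1$.

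The matrices $P_L-\frac cDI$, for $L\in\LL(h)$, thus form a compact subset of $\mathfrak h$ whose convex hull misses the origin. So there is $g\in\mathfrak h$ with $\langle g,P_L\rangle<0$ for all $L\in\LL(h)$. By closedness and the compactness of the Grassmannian, the same $g$ works in a neighborhood of $h$. A partition of unity gives a continuous map $g:\mathfrak h\to\mathfrak h\setminus\{0\}$ with $\langle g(h),P_L\rangle<0$ for all $L\in\LL(h)$. Let $R$ be large, and apply Brouwer's theorem to the map $h\mapsto Rg(h)/\|g(h)\|$ on the ball of radius $R$. We obtain $h$ with $\|h\|=R$ and
\begin{equation}\label{Eq:Negative}
\langle h,P_L\rangle<0\qquad\text{for all }L\in\LL(h).
\end{equation}

Since $\tr h=0$, the largest eigenvalue of $h$ is at least $R/(2D)$. Let $E$ be spanned by the eigenvectors of $h$ with non-negative eigenvalues. If $R$ is large enough in terms of the matrices $X_S$, then for every $S$,
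\[
\|(I-P_E)M_S(h)\|\leq e^{-R/(2D)}\|X_S\|\,\|X_S^{-1}\|\leq\eta/2 .
\]
By assumption, some $L$ $(\eta/2)$-approximates some $K\in\K$ at $h$. If $\dim E\geq c$, let $L'$ be a $c$-dimensional subspace of $E$ that contains $P_E(L)$. Otherwise, let $L'\supset E$ be spanned by eigenvectors for the $c$ largest eigenvalues of $h$. In both cases $L'\supset P_E(L)$ and $\langle h,P_{L'}\rangle\geq0$. For $S\ni K$ and $M=M_S(h)$ we have
\[
\|(I-P_{L'})M\|\leq\|M-P_EP_LM\|\leq\|M-P_EM\|+\|M-P_LM\|\leq\eta .
\]
Hence $L'\in\LL(h)$, contrary to (\ref{Eq:Negative}).
\end{proof}

Fix $h$ as in Proposition \ref{Prop:Position}. For $K\in\K$, let $C_K$ be the convex cone generated by the vectors $e^h\hat x$ with $x\in K$. The columns of $M_S(h)$, for $S\ni K$, lie in $C_K$ and have length at most $1$. Every subspace of dimension at most $c$ is at distance more than $\eta/(2\sqrt D)$ from one of these columns. We can therefore choose columns $v_0,\ldots,v_c$, each at least that far from the span of the preceding ones. By compactness there is $\theta=\theta(d)\in(0,1]$ such that $\|\sum\alpha_iv_i\|\geq\theta\max|\alpha_i|$ for all real $\alpha_i$.

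Put $\delta=\theta/(4D)$. Let $\mathcal N$ be a $\delta$-net in the Grassmannian of $(r+1)$-dimensional subspaces of $\reals^D$, for the metric $\|P_F-P_{F'}\|$. Its size $f(d)$ can be bounded in terms of $d$. We claim that some $F\in\mathcal N$ contains a non-zero vector of $C_K$.

Let $V=\lin(v_0,\ldots,v_c)$, $u=\sum v_i$ and $F_0=\reals u\oplus V^\perp$. Then $\dim F_0=r+1$, and we choose $F\in\mathcal N$ within distance $\delta$ of $F_0$. As $\dim F+\dim V=D+1$, there is a unit vector $y\in F\cap V$. We have $P_{F_0}y=\alpha u$, where we may assume that $\alpha\geq0$, and $\|y-\alpha u\|\leq\delta$. Thus $\alpha\geq(1-\delta)/\|u\|\geq1/(2D)$. The coefficients of $y-\alpha u$ in the basis $v_0,\ldots,v_c$ are at most $\delta/\theta=1/(4D)$ in absolute value. So $y$ is a positive combination of the $v_i$, which proves the claim.

It follows that the non-empty sets $\{x\in\reals^d\mid e^h\hat x\in F\}$, for $F\in\mathcal N$, are $r$-flats that together cross $\K$. $\Box$

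\section{Proof of Theorem \ref{Thm:Construction}}\label{Sec:Construction}

Put
\[
\rho=d/c\geq1,\qquad g=\lceil8\rho\rceil,\qquad b=gk,\qquad N=\binom{3b+k-4}{k-1}.
\]
We have $(3b+k-4)/(k-1)\leq6g+1\leq55\rho$, so $N\leq(55e\rho)^{k-1}\leq(150\rho)^{k-1}$. The hypothesis says that $d\geq(160\rho)^k$, that is, $c\geq160^k\rho^{k-1}$. Bernoulli's inequality gives $160^k\geq2(k+3)150^{k-1}$. Hence
\begin{equation}\label{Eq:Budget}
4d/g\leq c/2\qquad\text{and}\qquad(k+3)N\leq c/2 .
\end{equation}
Fix $n\geq k$. We abbreviate $T\setminus\{s\}$ to $T-s$, and $T\cup\{t\}$ to $T+t$.

\medskip
\noindent{\bf The construction.} Let $V_j$ be the space of real homogeneous polynomials of degree $j$ in the variables $\xi_0,\ldots,\xi_{b-1}$, with the monomials as an orthonormal basis. Put $v(\sigma)=\sum_{q=0}^{b-1}\sigma^q\xi_q\in V_1$. Let $A=A_0\uplus\cdots\uplus A_d$ be an index set with $|A_j|=2^j$, and write $j(a)=j$ for $a\in A_j$. Let $\W$ be the vector space of all tuples $W=(W_a)_{a\in A}$ of linear maps $W_a:V_{k-1}\to V_1$. Choose
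\begin{itemize}
\item real numbers $\sigma_1,\ldots,\sigma_n$,
\item linear maps $G_a:V_k\to\reals^d$, for $a\in A$, and
\item tuples $W^1,\ldots,W^n\in\W$,
\end{itemize}
so that all these numbers and matrix entries are algebraically independent over $\mathbb Q$. For $T\subset[n]$ let $z_T=\prod_{s\in T}v(\sigma_s)\in V_{|T|}$. For $0<\eps<1$, define a bilinear map $U_\eps:\W\times(V_{k-1}\otimes V_{k-1})\to\reals^d$ by
\[
U_\eps(W,\,z\otimes z')=\sum_{a\in A}\eps^{j(a)}\,G_a\big(W_a(z)\cdot z'\big).
\]
For every $k$-subset $S\subset[n]$ and every $t\in[n]$, put
\[
x_S=\sum_{s\in S}U_\eps\big(W^s,\,z_{S-s}^{\otimes2}\big),\qquad K_t=\conv\{x_S\mid t\in S\}.
\]
The polytopes $K_t$ are $k$-wise intersecting. We will show that they have the required property when $\eps$ is small. In the rest of this section, the constants in $O(\cdot)$ may depend on all the data fixed so far, including $n$, but not on $\eps$ or on the weights of a convex combination.

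\medskip
\noindent{\bf Three properties of the polynomials $z_T$.}

\begin{lemma}\label{Lem:Span}
For each $p\in\{1,2,3\}$, the tensors $z_T^{\otimes p}$ with $|T|=k-1$ span a space of dimension at most $N$.
\end{lemma}

\begin{proof}
Each coordinate of $z_T^{\otimes p}$ is the value at $(\sigma_s)_{s\in T}$ of a fixed symmetric polynomial of degree at most $3b-3$ in each of its $k-1$ variables. These polynomials form a space of dimension $N$.
\end{proof}

We denote by $\HH$ the span of the tensors $z_T^{\otimes 2}$ with $|T|=k-1$.

\begin{lemma}\label{Lem:Expand}
For every subspace $Z\subset V_{k-1}$, the space $V_1Z=\sum_q\xi_qZ$ has dimension at least $g\dim Z$.
\end{lemma}

\begin{proof}
Fix a monomial order. The dimension of a space of polynomials equals the number of leading monomials of its elements. Each leading monomial of $Z$ has $b$ multiples of degree $k$, all of which are leading monomials of $V_1Z$. Each monomial of degree $k$ arises in this way at most $k$ times.
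\end{proof}

The next lemma will control the terms of the indices other than $t$ in a point of $K_t$.

\begin{lemma}\label{Lem:Cubes}
Let $T_1,\ldots,T_m$ be distinct $(k-1)$-subsets of $[n]$. There is $\B\subset\{T_1,\ldots,T_m\}$ with $|\B|\leq N$ such that, for every $p\in[m]$ and every $s\in T_p$, at least one of the following holds:
\begin{enumerate}
\item[(a)] $V_1\cdot z_{T_p-s}\subset\lin(z_{T_1},\ldots,z_{T_p})$;
\item[(b)] $z_{T_p-s}^{\otimes2}\in\lin\{z_{T-s}^{\otimes2}\mid T\in\B,\ s\in T\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\B$ consist of those $T_q$ for which $z_{T_q}^{\otimes3}$ is not in the span of the earlier cubes. Then $|\B|\leq N$ by Lemma \ref{Lem:Span}, and for each $p$ we can write
\begin{equation}\label{Eq:Cubes}
z_{T_p}^{\otimes3}=\sum_{q\leq p,\ T_q\in\B}\alpha_q\,z_{T_q}^{\otimes3}.
\end{equation}
Fix $s\in T_p$, and let $Z=\lin\{z_{T_q}\mid q\leq p,\ s\notin T_q\}$.

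Suppose that $z_{T_p}=v(\sigma_s)z_{T_p-s}$ lies in $Z$. Both $Z$ and $z_{T_p-s}$ are defined over the field $\mathbb Q(\sigma_u:u\neq s)$, over which $\sigma_s$ is transcendental. Hence $v(\sigma)z_{T_p-s}\in Z$ for every real $\sigma$. The forms $v(\sigma)$ span $V_1$, so (a) holds.

Otherwise, choose a linear functional that vanishes on $Z$ and equals $1$ on $z_{T_p}$, and apply it to the first tensor factor in (\ref{Eq:Cubes}). This expresses $z_{T_p}^{\otimes2}$ as a combination of tensors $z_T^{\otimes2}$ with $T\in\B$ and $s\in T$. Multiplication of both factors by $v(\sigma_s)$ is an injective linear map. Cancelling it gives (b).
\end{proof}

\noindent{\bf The points of one set $K_t$.} Our main step says that, modulo a small subspace, every point of $K_t$ is the image of a small perturbation of $W^t$ under a surjective linear map from a family with few parameters.

\begin{proposition}\label{Prop:Point}
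For every $t\in[n]$, $\eps\in(0,1)$ and $y\in K_t$, there are $H\in\HH$, $\widetilde W\in\W$, a set $E\subset[n]-t$ with $|E|\leq d$, and a list $Y$ of at most $c-N-1$ polynomial maps $\reals\to\reals^d$, with the following properties. Here $Y(\eps)$ denotes the span of the values of these maps at $\eps$.
\begin{enumerate}
\item[(i)] The linear map $U_\eps(\cdot,H):\W\to\reals^d$ is surjective.
\item[(ii)] $\|\widetilde W-W^t\|=O(\eps)$, and $y-U_\eps(\widetilde W,H)\in Y(\eps)$.
\item[(iii)] The list $Y$ belongs to a finite collection that does not depend on $\eps$ or $y$. Its coefficients lie in the field generated by the numbers $\sigma_u$, the entries of the maps $G_a$, and the entries of the tuples $W^s$ with $s\in E$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $y=\sum_T\lambda_Tx_{T+t}$ as a convex combination, where $T$ ranges over the $(k-1)$-subsets of $[n]-t$. Put $H=\sum_T\lambda_Tz_T^{\otimes2}$. Then
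\begin{equation}\label{Eq:Split}
y=U_\eps(W^t,H)+\sum_T\sum_{s\in T}\lambda_T\,U_\eps\big(W^s,\,z_{T-s+t}^{\otimes2}\big).
\end{equation}

\noindent{\it Step 1: choosing a scale.} For every integer $i$, let
\[
Z_i=\lin\{z_T\mid\lambda_T\geq\eps^i\},\qquad \Phi(i)=\sum_{a\in A}\dim Z_{i-j(a)}=\sum_{j=0}^d2^j\dim Z_{i-j}.
\]
We have $\Phi(i)=0$ for $i<0$, and $\Phi(i)\geq2^d$ for large $i$. Lemma \ref{Lem:Span} gives $\dim Z_{i+1}\leq N$, and hence $\Phi(i+1)\leq N+2\Phi(i)$. From now on, $i$ is the least integer with $\Phi(i)\geq d/g$. Applying the last inequality twice, starting from $\Phi(i-1)<d/g$, we get
\begin{equation}\label{Eq:Scale}
\Phi(i)\geq d/g\qquad\text{and}\qquad\Phi(i+1)<3N+4d/g .
\end{equation}

\noindent{\it Step 2: the term of $t$.} We claim that every $x\in\reals^d$ equals $U_\eps(W,H)$ for some $W\in\W$ with $\|W\|=O(\eps^{-i}\|x\|)$. In particular, (i) holds.

Take $a\in A$, a set $T$ with $\lambda_T\geq\eps^{i-j(a)}$, and a variable $\xi_q$. Lemma \ref{Lem:Jacobi} gives $w\in V_{k-1}$ with $\|w\|=O(1)$ and $\sum_{T'}\lambda_{T'}\langle w,z_{T'}\rangle z_{T'}=\lambda_Tz_T$. Let $W\in\W$ have the single non-zero component
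\[
W_a(z)=\frac{\langle w,z\rangle}{\eps^{j(a)}\lambda_T}\,\xi_q .
\]
Then $\|W\|=O(\eps^{-i})$ and $U_\eps(W,H)=G_a(\xi_qz_T)$.

The vectors $G_a(\xi_qz_T)$ obtained in this way span the image of $\bigoplus_aV_1Z_{i-j(a)}$ under the map $(f_a)_a\mapsto\sum_aG_a(f_a)$. By Lemma \ref{Lem:Expand} and (\ref{Eq:Scale}), this direct sum has dimension at least $g\Phi(i)\geq d$. It is defined over $\mathbb Q(\sigma_1,\ldots,\sigma_n)$, and the maps $G_a$ are generic over that field, so its image is $\reals^d$. Thus some $d$ of the vectors form a basis of $\reals^d$. Only finitely many bases can occur, and they do not involve $\eps$. Expanding $x$ in such a basis proves the claim.

\medskip
\noindent{\it Step 3: the terms of the other indices.} Order the sets $T$ by non-increasing weight $\lambda_T$, and let $\B$ be given by Lemma \ref{Lem:Cubes}. Put $E=\bigcup\B$, so that $t\notin E$ and $|E|\leq(k-1)N\leq d$. Let the list $Y$ consist of
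\begin{itemize}
\item the constant vectors $G_a(v(\sigma_t)z_T)$, where $a\in A$ and $z_T$ runs through a basis of $Z_{i+1-j(a)}$, and
\item the vectors $U_\eps(W^s,z_{T-s+t}^{\otimes2})$ with $T\in\B$ and $s\in T$, viewed as polynomials in $\eps$.
\end{itemize}
This list satisfies (iii). By (\ref{Eq:Scale}) and (\ref{Eq:Budget}), its length is at most
\[
\Phi(i+1)+(k-1)N<4d/g+(k+2)N\leq c-N .
\]

Consider the summand of (\ref{Eq:Split}) indexed by a pair $(T,s)$. If alternative (b) of Lemma \ref{Lem:Cubes} holds, multiply both tensor factors in (b) by $v(\sigma_t)$ and apply $U_\eps(W^s,\cdot)$. This shows that the summand lies in $Y(\eps)$. If alternative (a) holds, write the summand as
\[
\sum_{a\in A}\lambda_T\,\eps^{j(a)}\,G_a\Big(v(\sigma_t)\cdot W^s_a(z_{T-s+t})\cdot z_{T-s}\Big),
\]
and consider each $a$ separately. Suppose that $\lambda_T\geq\eps^{i+1-j(a)}$. Every set preceding $T$ satisfies the same inequality, so (a) gives $V_1\cdot z_{T-s}\subset Z_{i+1-j(a)}$, and the term of $a$ lies in $Y(\eps)$. If instead $\lambda_T<\eps^{i+1-j(a)}$, the term has norm $O(\eps^{i+1})$.

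We conclude that $y-U_\eps(W^t,H)-x\in Y(\eps)$ for some $x$ with $\|x\|=O(\eps^{i+1})$. By Step 2, $x=U_\eps(W,H)$ with $\|W\|=O(\eps)$. Then $\widetilde W=W^t+W$ satisfies (ii).
\end{proof}

\noindent{\bf Counting parameters.} Put $m=c(d+1)+2\leq(d+1)^2$. Suppose, for a contradiction, that for each $\eps$ in a sequence tending to zero some $r$-flat $F_\eps$ crosses more than $2(d+1)^3\geq(2d+1)m$ of the sets $K_t$. For each crossed set, apply Proposition \ref{Prop:Point} to a point of $F_\eps\cap K_t$. This gives $H_t$, $\widetilde W^t$, $E_t$ and $Y_t$ with
\[
U_\eps(\widetilde W^t,H_t)\in F_\eps+Y_t(\eps).
\]

Join two crossed indices $s,t$ by an edge if $s\in E_t$ or $t\in E_s$. Every subgraph of this graph has average degree at most $2d$, so the graph is $(2d+1)$-colorable. Hence there is a set $J$ of $m$ crossed indices with $E_t\cap J=\emptyset$ for all $t\in J$. After passing to a subsequence, $J$ and the lists $Y_t$, for $t\in J$, do not depend on $\eps$.

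Let $\mathbb K$ be the field generated by the numbers $\sigma_u$, the entries of the maps $G_a$, and the entries of the tuples $W^s$ with $s\notin J$. The lists $Y_t$, for $t\in J$, are defined over $\mathbb K$. The coordinates of the point $(W^t)_{t\in J}\in\W^J$ are algebraically independent over $\mathbb K$.

Let $\Sigma\subset\W^J$ consist of all tuples $(X^t)_{t\in J}$ for which there exist $\eps\in(0,1)$, an $r$-flat $F$, and tensors $H_t\in\HH$, such that for every $t\in J$,
\[
U_\eps(\cdot,H_t)\ \text{is surjective}\qquad\text{and}\qquad U_\eps(X^t,H_t)\in F+Y_t(\eps).
\]
This set is defined by a first-order formula over $\mathbb K$. The flat $F$ is given by $c$ affine equations, so the parameters $(\eps,F,(H_t))$ range over a set of dimension at most $1+c(d+1)+mN$. The flat $F+Y_t(\eps)$ has dimension at most $r+c-N-1=d-N-1$. By surjectivity, once the parameters are fixed, each $X^t$ is confined to an affine subspace of $\W$ of codimension at least $N+1$. Therefore
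\[
\dim\Sigma\ \leq\ 1+c(d+1)+mN+m(\dim\W-N-1)\ =\ m\dim\W-1 .
\]

So some non-zero polynomial over $\mathbb K$ vanishes on $\Sigma$, and hence on its closure. The points $(\widetilde W^t)_{t\in J}$ belong to $\Sigma$, and they converge to $(W^t)_{t\in J}$ as $\eps\to0$. This contradicts algebraic independence.

Thus, for all sufficiently small $\eps$, no $r$-flat crosses more than $2(d+1)^3$ of the sets $K_t$. The same then holds for flats of smaller dimension. $\Box$

\section{Discussion}\label{Sec:Discussion}

\noindent{\bf Three dimensions.} Lemma \ref{Lem:Greedy} is not sharp for small parameters, and Theorem \ref{Thm:Tight} itself contains Theorem \ref{Thm:Rubin}. Suppose that a set of $2$-dimensional subspaces of $\reals^4$ has no two members with trivial intersection. Then its members all contain a common line, or all lie in a common hyperplane. In either case $\frac12I$ is not an average of their projections, so the set is not tight.

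\medskip
\noindent{\bf Crossing the family with a single flat.} B\'ar\'any and Kalai \cite{BaranyKalai} exhibit five pairwise intersecting convex sets in $\reals^3$ without a line transversal. The same phenomenon occurs for all parameters.

\begin{theorem}\label{Thm:Single}
Let $0\leq r<d$ and $k\geq1$. Every finite $k$-wise intersecting family of convex sets in $\reals^d$ is crossed by a single $r$-flat if and only if $k\geq d-r+1$.
\end{theorem}

\begin{proof}
In view of Theorem \ref{Thm:Horn}, it is enough to give a counterexample for $k=d-r$. For any $k$ linear subspaces of $\reals^d$ of dimension $k$, a generic linear map $\reals^d\to\reals^k$ is bijective on each of them. By compactness, there are $\gamma>0$ and linear maps $\pi_1,\ldots,\pi_m:\reals^d\to\reals^k$ of norm at most $1$ such that any $k$ such subspaces are suited by a common $\pi_j$. Here $\pi_j$ {\it suits} $L$ if $\|\pi_ju\|\geq\gamma\|u\|$ for all $u\in L$.

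Put $\delta_1=1/4$. Given $\delta_j$, choose a finite set $Q_j\subset\reals^k$ that comes within distance $\gamma\delta_j$ of every point of norm at most $2$, and in which any $k$ or fewer vectors are linearly independent. Let $\theta_j>0$ be the least norm of a convex combination of at most $k$ elements of $Q_j$. Put $\delta_{j+1}=\min\{\delta_j/2,\theta_j/4\}$.

For each $k$-dimensional subspace $L$ and each unit vector $u_0\in L$, define $u_1,\ldots,u_m\in L$ as follows. If $\pi_j$ suits $L$, choose $u_j\in L$ with $\|u_j-u_{j-1}\|\leq\delta_j$ and $\pi_ju_j\in Q_j$. Otherwise put $u_j=u_{j-1}$. All these vectors stay within distance $1/2$ of $u_0$, so the choices are possible. Moreover, $\|u_m-u_j\|\leq\theta_j/2$ for $j\in[m]$. Let $X$ be the set of all the resulting vectors $u_m$.

Take at most $k$ elements of $X$, and let $q$ be the point of their convex hull nearest to the origin. Some $\pi_j$ suits all the subspaces from which they arose, so $\|q\|\geq\|\pi_jq\|\geq\theta_j/2$. Put $\theta=\min_j\theta_j/2$. Each of the chosen elements $u$ satisfies $\langle u,q/\|q\|\rangle\geq\|q\|\geq\theta$. Hence the compact convex sets
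\[
K_u=\{x\in\reals^d\mid\|x\|\leq1,\ \langle u,x\rangle\geq\theta\},\qquad u\in X,
\]
are $k$-wise intersecting.

Every $r$-flat has the form $p+L^\perp$ with $\dim L=k$ and $p\in L$. Start from $u_0=-p/\|p\|$, or from any unit vector of $L$ if $p=0$. The resulting $u\in X\cap L$ satisfies $\langle u,p\rangle\leq0$, so the flat misses $K_u$. Missing a compact set is an open condition, and the $r$-flats that meet the unit ball form a compact space. So finitely many of the sets $K_u$ already have no transversal $r$-flat.
\end{proof}

\noindent{\bf Open problems.}
\begin{enumerate}
\item Theorem \ref{Thm:Main} leaves the constant factors open. Does $(d-r(2,d))/\sqrt d$ converge, and if so, to what?
\item Is $r(k,d)=r^*(k,d)$ for all $k$ and $d$?
\item Does the upper bound in Corollary \ref{Cor:k} hold under the weaker assumption that among any $p$ sets some $k$ have a common point, with a number of flats that depends on $p$ and $d$?
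\end{enumerate}

\appendix
\section{Proof of Lemma \ref{Lem:Jacobi}}\label{App}

If $\lambda_iz_i=0$, take $w=0$. Otherwise discard the vectors of weight zero; there are only finitely many ways in which this can happen. Choose orthonormal coordinates in the span of the remaining vectors, and let $Z$ be the matrix that has these vectors as its rows. Let $\Lambda$ be the diagonal matrix of their weights. We need to solve $Z^T\Lambda Zw=Z^T\Lambda e_i$.

Let $Z'$ be obtained from $Z$ by replacing its $q$-th column with $e_i$. By Cramer's rule and the Cauchy--Binet formula,
\[
w_q=\frac{\det(Z^T\Lambda Z')}{\det(Z^T\Lambda Z)}=\frac{\sum_B\lambda_B\det Z_B\det Z'_B}{\sum_B\lambda_B(\det Z_B)^2}.
\]
Here $B$ ranges over the sets of rows for which the square submatrix $Z_B$ is invertible, and $\lambda_B=\prod_{j\in B}\lambda_j$. So $w_q$ is a weighted average of the finitely many numbers $\det Z'_B/\det Z_B$, which do not depend on the weights. $\Box$

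\end{document}
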